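\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theo}{Theorem}
\newtheorem*{theoA}{Theorem A}
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}[pro]{Lemma}
\newtheorem{defi}[pro]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\def\mr{\mathbb R}
\def\mc{\mathbb C}
\def\ep{\varepsilon}
\def\p{\partial}
\def\pb{\bar\partial}
\def\nab{\nabla}
\def\ls{\lesssim}
\def\cE{\mathcal E}
\def\cM{\mathcal M}
\def\indic{\mathbf 1}
\def\step#1{\medskip\noindent{\it #1}}

\title{Weighted Fekete Sets are Conformal Polycrystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the minimizers of the Hamiltonian of the two-dimensional Coulomb gas, or weighted Fekete sets, for a general smooth potential. The triangular lattice has recently been shown to minimize the renormalized energy of Sandier and Serfaty. This determines the pattern seen in a typical microscopic window, but not how distant windows are related.

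Starting from the auxiliary functions which prove universal optimality, we show that these sets have long-range orientational order. Along subsequences, the local orientation $\theta$ of the lattice converges strongly to a macroscopic field of special bounded variation. Away from its jumps, which are the grain boundaries, this field obeys the law $\nabla\theta=-\frac12\nabla^\perp\log m_0$, where $m_0$ is the equilibrium density. The grain boundaries have infinite length in every open set where $\log m_0$ is not harmonic. This gives the form of the limiting point process at zero temperature. The results extend to the Coulomb gas when $\beta\ge\sqrt n\log n$.
\end{abstract}

\noindent{\bf keywords:} Coulomb gas, Fekete sets, Abrikosov lattice, renormalized energy, orientational order, conformal crystal, grain boundaries, dislocations.

\section{Introduction}

This paper is about the large scale arrangement of points $X_1,\dots,X_n\in\mr^2\simeq\mc$ which minimize, or nearly minimize,
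\begin{equation}\label{wn}
w_n(X_1,\dots,X_n)=-\sum_{i\ne j}\log|X_i-X_j|+n\sum_{i=1}^nV(X_i).
\end{equation}
The minimizers are the {\it weighted Fekete sets}. They are the ground states of the Coulomb gas, whose law $\mathbb P_n^\beta$ has a density proportional to $e^{-\frac\beta2w_n}$.

Sandier and Serfaty \cite{ss} showed that the term of order $n$ in $w_n$ is the average of a renormalized energy $W$ over the blow-up limits of the configuration. They left three questions: whether the triangular lattice minimizes $W$, whether there is a large deviations principle at speed $n$, and what the limiting processes are. The second was answered by Lebl\'e and Serfaty \cite{ls}. A positive, computer-assisted answer to the first was given in 2026 in \cite{oa1,oa2}. Muratov and Simon \cite{ms} have announced another proof, with rigidity estimates on flat tori.

We address the third question at zero temperature. Knowing the minimizers of $W$ does not settle it. Indeed $W$ is invariant under rotations and does not see energies that are $o(n)$. A patchwork of lattices, with unrelated orientations and patches of any size between $n^{-1/2}$ and $1$, is optimal at order $n$. The known results therefore leave open whether a Fekete set is ordered over macroscopic distances, which is what one means by a crystal.

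There is also a geometric obstruction to such order. The points must follow the equilibrium density $m_0=\Delta V/4\pi$. A triangular pattern with this density, and with no shear and no defect, would be the preimage of a lattice under a holomorphic map $f$ with $|f'|^2=m_0$. Its orientation $\theta=-\arg f'$ would satisfy
\begin{equation}\label{law}
\nab\theta=-\tfrac12\nab^\perp\log m_0,\qquad \nab^\perp=(-\p_2,\p_1).
\end{equation}
Such patterns are called {\it conformal crystals} in the physics literature \cite{rp}. They can exist only where $\log m_0$ is harmonic. For other densities one expects dislocations \cite{ks,mm}, and large computations on a related problem display grains of nearly uniform orientation \cite{ln}.

We prove that macroscopic order holds nevertheless, and that \eqref{law} is true almost everywhere for {\it every} potential in our class, although its right-hand side is in general not a gradient. The whole incompatibility is carried by jumps of $\theta$. No part of it is absorbed by a diffuse cloud of dislocations.

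The closest earlier results concern short-range models. Lauteri and Luckhaus \cite{ll} derived purely discontinuous rotation fields from a continuum energy with quantized dislocations, in which the Read--Shockley law \cite{rs} appears; see also \cite{fgs}. Polycrystals were obtained for sticky disks in \cite{dnp,fks}. For Coulomb systems, the equidistribution of the energy of minimizers is proved in \cite{rns}, and quantitative expansions of the energy in \cite{as}. Here the interaction has long range, the density varies, and no reference lattice is assumed.

We do {\it not} prove that the gas freezes at a fixed large $\beta$. That problem, the counterpart of the fluid phase of \cite{bl}, remains open. Our result with temperature requires $\beta$ to grow with $n$.

\subsection{The assumptions and the excess energy}

We assume that $V$ is $C^\infty$ and satisfies the hypotheses of \cite{ss}. That is, $\Delta V$ lies between two positive constants, $V/2-\log|X|$ tends to $+\infty$, $e^{-\beta_1(V/2-\log|X|)}$ is integrable at infinity for some $\beta_1>0$, and the support $\Sigma$ of the equilibrium measure $\mu_0=m_0\indic_\Sigma\,dX$ has a $C^1$ boundary. We write $I(\mu_0)$ for the mean-field energy. We write $\zeta$ for the effective potential of \cite[Section 1.1]{ss}. It vanishes exactly on $\Sigma$, is comparable to $\dist(\cdot,\Sigma)^2$ near $\Sigma$, and tends to $+\infty$ at infinity.

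We extend $m_0$ from $\Sigma$ to a smooth positive function on $\mr^2$, constant outside a compact set. The blown-up objects are
$$\ep=n^{-1/2},\quad x_i=X_i/\ep,\quad \Sigma'=\Sigma/\ep,\quad m(x)=m_0(\ep x),\quad \mu=m\indic_{\Sigma'}dx,\quad\nu=\sum_i\delta_{x_i},\quad\sigma=\nu-\mu .$$
The splitting formula of \cite{ss} reads
$$w_n=n^2I(\mu_0)-\frac n2\log n+2F+2n\sum_i\zeta(X_i),\qquad F=-\frac12\iint_{x\ne x'}\log|x-x'|\,d\sigma\,d\sigma .$$
Let $w_\triangle$ be the energy per point of the triangular lattice of density one, see \eqref{wtri}. We put $\cM=\int(w_\triangle-\frac14\log m)\,d\mu$, so that $\alpha=2\cM/n$ is the constant so denoted in \cite{ss}. The {\it excess} of a configuration is
\begin{equation}\label{excess}
\cE=\frac12\Big(w_n-n^2I(\mu_0)+\frac n2\log n-\alpha n\Big)=F-\cM+n\sum_i\zeta(X_i).
\end{equation}
Throughout, $n$ is large, and the constants in $\ls$ and $O(\cdot)$ do not depend on $n$ or on the configuration.

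\subsection{The triangular lattice and its auxiliary functions}

Let $d=(2/\sqrt3)^{1/2}$ and $\Lambda=d(\mathbb Z+e^{i\pi/3}\mathbb Z)$, which has covolume one. Set
$$G_s(x)=e^{-\pi s|x|^2},\qquad\Theta(s)=\sum_{p\in\Lambda\setminus0}G_s(p),\qquad h(s)=\Theta(s)-\frac1s .$$
Then
\begin{equation}\label{wtri}
w_\triangle=\int_0^\infty\big(h(t)+e^{-\pi t}\big)\frac{dt}{4t}.
\end{equation}
We use the following result, with $\hat f(\xi)=\int f(x)e^{-2i\pi x\cdot\xi}dx$.

\begin{theoA}[\cite{oa1,fp}]
For every $s>0$ there is a real radial Schwartz function $f_s$ such that
$$Q_s:=G_s-f_s\ge0,\qquad\hat f_s\ge0,\qquad\hat f_s(0)-f_s(0)=\Theta(s).$$
If $s\ge1$, there is moreover $c(s)>0$ such that $Q_s(x)\ge c(s)(d-|x|)^2$ for $|x|\le d$.
\end{theoA}

The first assertion is \cite[Lemma 6.2]{oa1}, in the form stated in \cite[Section 4]{fp}. The second is the margin certified in the proof of \cite[Lemma 5.2]{oa1}; it is written out in Steps 1 to 3 of the proof of \cite[Lemma 4.2]{fp}. Both references are preprints, and the proof is computer-assisted. This is our only input of that kind. We need no information on how $f_s$ depends on $s$.

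\subsection{Statement of main results}

We fix $\delta\in(0,\delta_0]$, where $\delta_0\le10^{-3}$ is an absolute constant chosen in Section \ref{seccoer}.

\begin{defi}\label{defreg}
A point $x_i$ is {\em regular} if exactly six other points satisfy $\sqrt{m(x_i)}\,|x_j-x_i|\le\frac32d$, and if for these six {\em neighbors} this quantity lies in $[d-\delta,d+\delta]$. Otherwise it is a {\em defect}. A {\em regular triangle} is one whose vertices are regular and are neighbors of each other.
\end{defi}

Regular triangles have disjoint interiors. Indeed a point inside one of them, or two crossing sides, would give a point too close to a regular point. Given a regular triangle, let $z\mapsto az+b\bar z$ be the linear part of an orientation preserving affine map sending it onto an elementary triangle of $\Lambda$. The pair $(a,b)$ is determined up to a common sixth root of unity. We may therefore define on the triangle the {\it orientation} and the {\it strain}
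\begin{equation}\label{defpsi}
\psi=\Big(\frac{\bar a}{|a|}\Big)^6,\qquad e=(e_1,e_2)=\Big(\frac{|a|}{\sqrt m}-1,\ \frac ba\Big)\in\mr\times\mc .
\end{equation}
We set $\psi=0$ and $e=0$ outside the regular triangles. For a lattice turned by the angle $\theta$ we have $\psi=e^{6i\theta}$, the usual hexatic order parameter. At the original scale we write $\Psi_n(X)=\psi(X/\ep)$.

The first theorem identifies the order of energy at which the question is decided.

\begin{theo}\label{thE}
We have $|\min\cE|\le C\sqrt n$. For every $K$ there is $C_K$ such that any configuration with $\cE\le K\sqrt n$ satisfies
\begin{equation}\label{bound}
\#\{\text{defects}\}+\int|e|^2+n\sum_i\zeta(X_i)\le C_K\sqrt n .
\end{equation}
\end{theo}

The next theorem is the main one. We refer to \cite{afp} for the space $SBV$ of functions of bounded variation whose derivative has no Cantor part. We denote by $\nab\Psi$ the approximate gradient of $\Psi$ and by $J_\Psi$ its jump set.

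\begin{theo}[Macroscopic structure of weighted Fekete sets]\label{thM}
Consider a sequence of weighted Fekete sets, or more generally of configurations with $\cE\le K\sqrt n$.

\smallskip
{\bf A. Long-range order.} A subsequence of $\Psi_n$ converges in $L^1(\mr^2)$ to some $\Psi\in BV(\mr^2)$ with $|\Psi|=\indic_\Sigma$ and $|D\Psi|(\mr^2)\le C_K$.

\smallskip
{\bf B. Conformal law.} In the interior of $\Sigma$, the function $\Psi$ belongs to $SBV$ and
\begin{equation}\label{law2}
\nab\Psi=-3i\,\Psi\,\nab^\perp\log m_0\qquad\text{almost everywhere.}
\end{equation}
This is \eqref{law} for $\Psi=e^{6i\theta}$.

\smallskip
{\bf C. Grain boundaries.} Let $U\subset\Sigma$ be an open set in which $\log m_0$ is not harmonic. Then $\mathcal H^1(J_\Psi\cap U)=+\infty$, and for large $n$ the number of defects $X_i\in U$ is at least $c\sqrt n$, for some $c>0$.

\smallskip
{\bf D. The limiting process.} Let $X$ be uniformly distributed in $\Sigma$. Along the subsequence, the pair formed by $X$ and the configuration $\{\sqrt n(X_i-X)\}_i$ converges in law to
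$$\Big(X,\ m_0(X)^{-1/2}e^{i\theta(X)}(\Lambda+Y)\Big),$$
where $e^{6i\theta}=\Psi$, and $Y$ is uniform in $\mc/\Lambda$ and independent of $X$.
\end{theo}

Part A gives $\limsup_n\int|\Psi_n(X+Z)-\Psi_n(X)|\,dX\le C_K|Z|$. Orientations thus remain correlated over a number of lattice spacings of order $\sqrt n$. Part D describes the limit object of \cite[Theorem 2]{ss} at the level of the points: above almost every $X$ it consists of a single lattice, and not of a mixture of orientations. For the Ginibre potential $V=|X|^2$, Part B says that the orientation changes only by jumps. If instead $\Delta\log m_0$ vanishes on no open set, the grain boundaries are dense in $\Sigma$. Their length is then infinite, while their length weighted by the angle of mismatch is finite.

\begin{theo}\label{thT}
There is $K$ such that $\mathbb P_n^\beta(\cE>K\sqrt n)\le e^{-n}$ for all large $n$ and all $\beta\ge\sqrt n\log n$. In this regime Theorem \ref{thM} applies almost surely to the Coulomb gas.
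\end{theo}

Two questions are left open.
\begin{itemize}
\item[-] Decide whether $\min\cE/\sqrt n$ converges, and find which jump sets are selected by exact minimizers.
\item[-] Decide whether orientational order persists for a fixed large $\beta$.
\end{itemize}

Section \ref{seclow} proves the lower bound in Theorem \ref{thE} together with \eqref{bound}. Section \ref{secup} constructs a configuration with excess $O(\sqrt n)$. In Section \ref{seceq} we derive an approximate differential equation for $\psi$. In Section \ref{secend} we apply it to high powers of $\psi$ to prove Theorem \ref{thM}, and we prove Theorem \ref{thT}.

\section{A lower bound at order $\sqrt n$}\label{seclow}

We write the logarithm as a superposition of Gaussians, as in \cite{ps}, and apply to each of them the linear programming bound of Cohn and Kumar \cite{ck}. The auxiliary function has to be tuned to the density, which varies. We therefore localize by a sliding argument in the spirit of \cite{cly}. With Gaussian windows, localization only shifts the parameter of the Gaussian.

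In this section we assume $\cE\le n$. Spread each point uniformly on a disc of radius one, and let $E$ be the electric field of the resulting charge minus $\mu$. Since $-\log$ is superharmonic and $m$ is bounded, $F\ge\frac1{4\pi}\int|E|^2-Cn$. Hence $\int|E|^2\ls n$ and $\sum\zeta(X_i)\ls1$. In particular $\sigma$ is supported in $B(0,R_0\sqrt n)$ for a fixed $R_0$. For a bounded Lipschitz function $\phi$ with $\nab\phi\in L^2$, an integration by parts gives
\begin{equation}\label{fluct}
\Big|\int\phi\,d\sigma\Big|\ls\int|\nab\phi||E|+\sum_i\sup_{B(x_i,1)}|\nab\phi| .
\end{equation}

Define
$$A_t=\iint_{x\ne x'}G_t(x-x')\,d\sigma\,d\sigma,\qquad H_t=\int h(t/m)\,d\mu .$$
We have $-\log|x|=\int_0^\infty(G_t(x)-e^{-\pi t})\frac{dt}{2t}$. Together with \eqref{wtri} this yields
\begin{equation}\label{gauss}
F-\cM=\int_0^\infty(A_t-H_t)\frac{dt}{4t}.
\end{equation}
Poisson summation gives $h(s)=-1+\Theta(1/s)/s$. Setting $\varpi(s)=\min(s,1/s)$, we deduce
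\begin{equation}\label{hb}
0\le1+h(s)\ls s,\qquad|h'(s)|+s|h'(s)|+s^2|h''(s)|\ls\varpi(s).
\end{equation}

\subsection{Localization}

The bounds on $Q_s$ that we need uniformly in $s$ follow from sharpness alone.

\begin{lem}\label{lemQ}
Let $q(s)=sh'(s)$. Then $\int Q_s=q(s)$ and $f_s(0)=-h(s)-q(s)$. Moreover, for all $R\ge0$,
\begin{equation}\label{tail}
\int_{|x|\ge R}Q_s\ls\varpi(s)(1+R)^{-2}.
\end{equation}
In particular $\int(1+|x|)Q_s\ls\varpi(s)$.
\end{lem}

\begin{proof}
Since $\hat f_s\ge0$, Poisson summation on $\lambda\Lambda$ gives
$$0\le\sum_{p\in\Lambda\setminus0}Q_s(\lambda p)\le\Theta(s\lambda^2)-\lambda^{-2}\hat f_s(0)+f_s(0)=h(s\lambda^2)+\lambda^{-2}\int Q_s+f_s(0).$$
The right-hand side vanishes at $\lambda=1$, hence so does its derivative. This proves the two identities. By \eqref{hb}, the right-hand side is then $O(\varpi(s)\eta^2)$ for $1\le\lambda\le1+\eta\le2$. Averaging over these $\lambda$, and viewing $Q_s$ as a function of the radius, we find
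$$\int_0^\infty Q_s(r)\,\frac{\#\{p\in\Lambda:\ r/(1+\eta)\le|p|\le r\}}{\eta r}\,dr\ls\varpi(s)\eta^2 .$$
When $r\ge C/\eta$ the number of lattice points here is at least $c\eta r^2$. This gives \eqref{tail} for $R\ge C$. For smaller $R$ we use $q\ls\varpi$.
\end{proof}

The windows are $\chi_y(x)=2\sqrt\ep\,e^{-2\pi\ep|x-y|^2}$, of width $n^{1/4}$. They satisfy $\int\chi_y(x)\chi_y(x')\,dy=G_\ep(x-x')$. Therefore
\begin{equation}\label{slide}
A_{t+\ep}=\int A_t^y\,dy,\qquad A_t^y:=\iint_{x\ne x'}G_t(x-x')\chi_y(x)\chi_y(x')\,d\sigma\,d\sigma .
\end{equation}
Given $y$ and $t$, we use the abbreviations
$$\chi=\chi_y,\quad\rho=m(y),\quad s=t/\rho,\quad f=f_s(\sqrt\rho\,\cdot),\quad Q=G_t-f,$$
and we let
$$D_t^y=\int\hat f\,|\widehat{\chi\sigma}|^2+\sum_{i\ne j}\chi(x_i)\chi(x_j)Q(x_i-x_j)\ \ge0 .$$

\begin{lem}\label{lemwin}
There is a function $\Xi\ge0$, independent of $t$ and with $\int\Xi\ls\sqrt n$, such that
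$$\Gamma_y(t):=A_t^y-\int\chi_y^2\,h(t/m)\,d\mu+(q-h)\Big(\frac t{m(y)}\Big)\int\chi_y^2\,d\sigma+\varpi(t)\,\Xi(y)\ \ge\ D_t^y .$$
\end{lem}

\begin{proof}
Put $u=\chi\,Q*(\chi m)$, and
$$P=\int\chi\,Q*(\chi\mu)\,d\mu,\qquad B=\int u\,d\mu-P .$$
We split $G_t=f+Q$. Since $Q\ge0$ and $\mu\le m$,
$$A_t^y-D_t^y\ge-f(0)\int\chi^2d\nu-2\int u\,d\nu+P=-f(0)\int\chi^2d\nu-2\int u\,d\sigma-P-2B .$$
Young's inequality gives $P\le\frac{q(s)}\rho\int\chi^2m\,d\mu$. Write $u=q(s)\chi^2+v$. With the value of $f(0)$ from Lemma \ref{lemQ}, we obtain
$$A_t^y-D_t^y\ge\int\chi^2\Big(h(s)-q(s)\frac{m-\rho}\rho\Big)d\mu-(q-h)(s)\int\chi^2d\sigma-2B-2\int v\,d\sigma .$$
There are three errors to estimate.

The expression in parentheses is the first order Taylor polynomial of $m\mapsto h(t/m)$ at $\rho$. Replacing it by $h(t/m)$ costs at most $C\varpi(t)\,\ep^2\int\chi^2|x-y|^2d\mu$. The factor of $\varpi(t)$ has integral $O(\ep n)$ in $y$.

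The term $B$ couples $\Sigma'$ to its complement. By \eqref{tail} and $\chi\le2\sqrt\ep$,
$$B\ls\varpi(t)\sqrt\ep\int_{\Sigma'}\chi(x)\,(1+\dist(x,\p\Sigma'))^{-2}dx .$$
Since $\p\Sigma$ is $C^1$, the factor of $\varpi(t)$ has integral $O(\sqrt n)$ in $y$.

Finally,
$$v(x)=\chi(x)\int Q(x')\big((\chi m)(x-x')-\rho\chi(x)\big)dx' .$$
The functions $\nab(\chi m)$ and $\chi(m-\rho)$ are $O(\ep)$, and their gradients are $O(\ep^{3/2})$. By Lemma \ref{lemQ}, $|\nab v|\ls\varpi(t)(\ep|\nab\chi|+\ep^{3/2}\chi)$. Then \eqref{fluct} gives
$$\Big|\int v\,d\sigma\Big|\ls\varpi(t)\,\ep^2\int e^{-\pi\ep|x-y|^2}\big(|E|\,dx+d\nu\big).$$
By the Cauchy--Schwarz inequality, the factor of $\varpi(t)$ has integral $O(\ep n)$ over $|y|\le2R_0\sqrt n$. For the other $y$ we use instead the bound $|\int v\,d\sigma|\ls\varpi(t)\,n\,e^{-\pi\ep|y|^2/2}$, which follows from $|v|\ls\varpi(t)\chi$.
\end{proof}

The function $\Phi_t(x)=\int(q-h)(t/m(y))\chi_y(x)^2dy$ satisfies $\|\nab\Phi_t\|_\infty\ls\varpi(t)\ep$ and $\|\nab\Phi_t\|_2\ls\varpi(t)$. Hence $|\int\Phi_t\,d\sigma|\ls\varpi(t)\sqrt n$ by \eqref{fluct}. From \eqref{slide} and \eqref{hb} we get
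$$\int\Gamma_y(t)\,dy\le A_{t+\ep}-H_t+C\varpi(t)\sqrt n\le A_{t+\ep}-H_{t+\ep}+C\varpi(t+\ep)\sqrt n .$$
For $t\le\ep$ we use $A_t\ge-n$, which holds because $\hat G_t\ge0$. It gives $A_t-H_t\ge-Cnt$. Inserting both bounds in \eqref{gauss}, we arrive at
\begin{equation}\label{mainlow}
\int_0^\infty\!\!\int\Gamma_y(t)\,dy\,\frac{dt}{4(t+\ep)}+n\sum_i\zeta(X_i)\le\cE+C\sqrt n .
\end{equation}
This proves $\min\cE\ge-C\sqrt n$.

\subsection{Control of the defects and of the strain}\label{seccoer}

Let $s\in[1,2]$. By Theorem A and the smoothness of $Q_s$, there is an integer $k=k(s)$ such that
\begin{equation}\label{unif}
Q_s(x)\ge\frac{(|x|-d)^2}k\ \text{ for }|x|\le d+\frac1k,\qquad(1+|\xi|^2)^2\hat f_s\le k,\qquad\int(1+|x|)|f_s|\le k .
\end{equation}
Among the countably many level sets of $k(\cdot)$, there is one, say $T_0$, whose closure $T$ has positive measure. We fix the corresponding $k$ and set $\delta_0=\min(\frac1{2k},10^{-3})$.

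\begin{lem}\label{lemlap}
There is $\delta'>0$ with the following property. Let $\lambda$ be a positive measure on $[0,\infty)$ such that $|\int e^{-\pi sr^2}d\lambda(r)-\Theta(s)|\le\delta'$ on a subset of $T$ of measure at least $|T|/2$. Then the mass of $[d-\frac\delta2,d+\frac\delta2]$ differs from $6$ by less than $\frac1{10}$, and the rest of $[0,1.6\,d]$ has mass less than $\frac1{10}$.
\end{lem}

\begin{proof}
Take counterexamples $\lambda_j$ with $\delta'\to0$. Along a subsequence, the closures of the corresponding subsets converge in Hausdorff distance to a compact set $T'$, and $|T'|\ge|T|/2$. The transforms of the $\lambda_j$ are eventually bounded at every $s>\min T'$. So a further subsequence converges vaguely to a measure $\lambda$, and the transforms converge locally uniformly for $s>\min T'$. The transform of $\lambda$ equals $\Theta$ on a set of positive measure, hence for all such $s$ by analyticity. Thus $\lambda=\sum_{p\ne0}\delta_{|p|}$. This measure has mass $6$ at $d$ and no other mass below $\sqrt3\,d$, which is a contradiction.
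\end{proof}

\begin{proof}[Proof of \eqref{bound}]
Call $x_i$ {\it crowded} if another point lies within $d/(2\sqrt{m(x_i)})$ of it, and {\it deep} if $B(x_i,R_1)\subset\Sigma'$, where $R_1$ is a large constant. Suppose $|y-x_i|\le\ep^{-1/2}$. Then $\chi(x_i)$ is comparable to $\sqrt\ep$, and $m(y)=m(x_i)+O(\sqrt\ep)$. Let
$$\lambda_{i,y}=\sum_{j\ne i}\frac{\chi(x_j)}{\chi(x_i)}\,\delta_{\sqrt\rho\,|x_i-x_j|},\qquad U_{i,y}(s)=\int e^{-\pi sr^2}d\lambda_{i,y}(r)-\Theta(s).$$
Since $f(0)+\Theta(s)=\rho\int f$, we have
$$\chi(x_i)U_{i,y}(s)=\sum_{j\ne i}\chi(x_j)Q(x_i-x_j)+f*(\chi\sigma)(x_i)+\Big[f*(\chi\mu)(x_i)-\rho\chi(x_i)\int f\Big].$$
Let $s\in T_0$. If $x_i$ is deep, the bracket is $O(\ep+\sqrt\ep/R_1)$ by \eqref{unif}. We fix $R_1$ so that it is at most $\delta'\chi(x_i)/3$. The points that are not crowded are uniformly separated. So \eqref{unif} and the Sobolev inequality give
$$\sum_{x_i\text{ not crowded}}|f*(\chi\sigma)(x_i)|^2\ls\|f*(\chi\sigma)\|_{H^2}^2\ls\int\hat f\,|\widehat{\chi\sigma}|^2 .$$
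Using also the first inequality of \eqref{unif}, we conclude from Lemma \ref{lemwin} that
\begin{multline}\label{coer}
\Gamma_y(m(y)s)\ge c\,\ep\sum_{i:\,|x_i-y|\le\ep^{-1/2}}\Big[\indic_{x_i\text{ crowded}}+\indic_{x_i\text{ deep, not crowded, }|U_{i,y}(s)|>\delta'}\\
+\indic_{x_i\text{ regular}}\sum_{x_j\text{ neighbor of }x_i}\big(\sqrt{m(y)}\,|x_i-x_j|-d\big)^2\Big].
\end{multline}
The left-hand side is continuous in $s$ and the right-hand side is lower semicontinuous. Hence \eqref{coer} holds for all $s\in T$.

The weights in $\lambda_{i,y}$ are $1+O(\sqrt\ep)$ at bounded distances. So if $x_i$ is a defect, Lemma \ref{lemlap} shows that $|U_{i,y}|>\delta'$ on at least half of $T$. We integrate \eqref{coer} over $s\in T$ and $y\in\mr^2$, and use \eqref{mainlow}. This bounds by $C_K\sqrt n$ the number of crowded points and of deep defects. It also gives
$$\sum_{x_i\text{ regular}}\ \sum_{x_j\text{ neighbor of }x_i}\big(\sqrt{m(x_i)}\,|x_i-x_j|-d\big)^2\le C_K\sqrt n,$$
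because replacing $m(y)$ by $m(x_i)$ costs $O(\ep)$ per point. On a regular triangle, $|e|$ is controlled by the errors in the three side lengths plus $O(\ep)$. Thus $\int|e|^2\le C_K\sqrt n$.

It remains to count the points that are neither deep nor crowded. Those within distance $R_1$ of $\p\Sigma'$ number $O(\sqrt n)$, by separation. Each of the others has $n\zeta(X_i)\ge c$, so they are controlled by \eqref{mainlow}.
\end{proof}

\section{A construction with excess of order $\sqrt n$}\label{secup}

The following statement completes the proof of Theorem \ref{thE}.

\begin{pro}\label{proup}
There is a configuration of $n$ points with $\cE\ls\sqrt n$.
\end{pro}

We first choose an orientation which follows \eqref{law} except near a hierarchy of grids. This is the device used by Alberti \cite{al} to prescribe the approximate gradient of an $SBV$ function. The mismatch is then concentrated on dislocations, which form walls as in \cite{rs}. Next we correct the density, and place one point in each cell of the resulting honeycomb. The $O(\sqrt n)$ points left over are added at the end.

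We write $u=O_*(r^{-j})$, for a positive function $r$, when $|\nab^ku|\le C_kr^{-j-k}$ for all $k\ge0$. We use two standard facts.
\begin{itemize}
\item[-] Let $r\ge1$ be bounded and $1$-Lipschitz, and let $c_0$ be a small constant. The {\it Whitney squares} of $r$ are the maximal dyadic squares $S$ with side $\ell_S\le c_0\min_Sr$. They tile the plane, $\ell_S$ is comparable to $r$ on $10S$, and the squares $10S$ have bounded overlap. There is a partition of unity $\phi_S=O_*(r^0)$ with $\phi_S$ supported in $2S$.
\item[-] A smooth function of integral zero, supported in a square of side $\ell$ and of size $O_*(\ell^{-j})$, is the divergence of a field of size $O_*(\ell^{1-j})$ supported in the same square. The same holds for the curl.
\end{itemize}
We set $A_0=-\frac12\nab^\perp\log m_0$ and $A(x)=\ep A_0(\ep x)$. We fix a disc $B'$ of radius $O(\sqrt n)$ which contains the $\sqrt n$-neighborhood of $\Sigma'$, and we let $B=2B'$.

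\subsection{A honeycomb with dislocations}

\step{Step 1: Choice of the orientation.} Let $J$ be the largest integer with $8^J\le\sqrt n$. For $0\le j\le J$, consider nested square grids $\mathcal G_j$ of mesh $L_j=2^{-j}\sqrt n$. We have $4^j\le L_j$, and both $4^J$ and $L_J$ are comparable to $n^{1/3}$. Let $\theta_{-1}=0$. Let $\theta_j$ be affine on each square of $\mathcal G_j$, and such that at the center of the square it agrees with $\theta_{j-1}$ and has gradient $A$. Since $|A|\ls\ep$ and $|\nab A|\ls\ep^2$, we have $|\theta_j-\theta_{j-1}|\ls4^{-j}$, and the slope of this difference is $O(4^{-j}/L_j)$. With $\varphi$ a radial mollifier supported in the unit disc, and $\varphi_s=s^{-2}\varphi(\cdot/s)$, put
$$\theta=\sum_{j=0}^J(\theta_j-\theta_{j-1})*\varphi_{4^j},\qquad r=\min\Big(1+\dist(\cdot,\p\Sigma'),\ \min_j\big(4^j+\dist(\cdot,\mathcal G_j)\big)\Big).$$
Then $1\le r\ls n^{1/3}$. The mollification changes the $j$-th term only within distance $4^j$ of $\mathcal G_j$. There $r\le2\cdot4^j$, and the derivatives of order $k$ of this term are $O(4^{-j(1+k)})$. Also $|\nab\theta_J-A|\ls L_J^{-2}$ almost everywhere, and $|\nab^kA|\ls L_J^{-2-k}$ for $k\ge1$. Summing over $j$ gives $\nab\theta-A=O_*(r^{-2})$. By the definition of $A$, the function $a=\sqrt m\,e^{-i\theta}$ therefore satisfies
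\begin{equation}\label{abd}
a=O_*(r^0),\qquad|\nab a|\ls\ep+r^{-2},\qquad\pb a=O_*(r^{-2}).
\end{equation}
The length of $\mathcal G_j\cap2B$ is $O(2^j\sqrt n)$. Hence
\begin{equation}\label{rint}
\int_{2B}r^{-7/4}\ls\sqrt n\,\Big(1+\sum_j2^j4^{-3j/4}\Big)\ls\sqrt n .
\end{equation}

\step{Step 2: Insertion of the dislocations.} The complex one-form $\omega_0=a\,dz$ has curl $\gamma=2i\pb a$. Consider the Whitney squares of $r$ which meet $B$. Choose a spanning tree of their adjacency graph, with its root outside $B'$. The numbers $t_S=\int\phi_S\gamma$ are bounded. Going from the leaves to the root, we write
$$t_S+\sum_{S'\text{ child of }S}t'_{S'}=b_S+t'_S,$$
where $b_S$ is a point of $\Lambda$ nearest to the left-hand side. At the root we take instead $t'_S=0$ and $b_S\in\mc$. All these numbers are bounded.

Let $p_S$ be the center of $S$, and let $u_S$ be a radial bump of mass one in $S$. On $B'$, the measure $\gamma-\sum b_S\delta_{p_S}$ is the sum of the pieces
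$$\phi_S\gamma-t_Su_S,\qquad t'_S\,(u_S-u_{\text{parent of }S}),\qquad b_S\,(u_S-\delta_{p_S}).$$
Each has integral zero and is the curl of a one-form supported in $10S$. For the first two, the form is $O_*(r^{-1})$. For the third it is a radial cutoff times a multiple of $d\arg(z-p_S)$. Subtracting these forms from $\omega_0$, we obtain a form $\omega_0+\omega_1$ whose curl in $B'$ is $\sum b_S\delta_{p_S}$.

\step{Step 3: Correction of the density.} For a one-form $\omega=\omega_z\,dz+\omega_{\bar z}\,d\bar z$, let $\mathcal L\omega=2\re(\bar a\,\omega_z)$. This is the first variation at $\omega_0$ of the Jacobian $|\omega_z|^2-|\omega_{\bar z}|^2$. We have $\int\phi_S\,\mathcal L\omega_1=O(\ell_S)$, and we first cancel this number by adding a pair of dislocations.

Let $|p-p_S|\le\ell_S/10$. Let $g$ be the principal branch of $\frac1{2\pi}\arg\frac{z-p}{z-p_S}$, multiplied by a cutoff supported in $S$ and equal to $1$ on $B(p_S,\ell_S/5)$. It jumps by $1$ across the segment $[p_S,p]$. Its pointwise differential $dg$ extends to a smooth closed form away from $p$ and $p_S$, with integer periods. Moreover $\int\nab g=\pm(p-p_S)^\perp$ and $\int|\nab g|\le C\ell_S$, with $C$ absolute. If $c_0$ is small, $a$ is nearly constant on $S$. It follows that for $b\in\Lambda$, the continuous function $p\mapsto\int\mathcal L(b\,dg)$ takes every value in $[-c|b|\ell_S,c|b|\ell_S]$. We fix $b$ large enough, and choose $p$ so that $\omega_S=b\,dg$ satisfies
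$$\int\big(\phi_S\,\mathcal L\omega_1+\mathcal L\omega_S\big)=0 .$$
We call {\it marked} all the points $p_S$ and $p$, and we let $\rho$ be the minimum of $r$ and of the distance to the marked points.

The last integrand is the sum of a smooth term $O_*(r^{-1})$ and of boundedly many terms $u=O_*(|z-p'|^{-1})$, with $p'$ marked. Such a term is the divergence of
$$(z-p')\int_0^1u\big(p'+t(z-p')\big)\,t\,dt=O_*(|z-p'|^0).$$
We cut these fields off at scale $\ell_S$. What remains of the integrand is smooth, is $O_*(r^{-1})$, and has integral zero, so it is also a divergence. Summing over $S$, we find a field $\xi=O_*(\rho^0)$ such that
$$\dv(m\xi)=-\mathcal L\omega_1-\sum_S\mathcal L\omega_S\qquad\text{in }B' .$$
View $\xi$ as a complex function. By \eqref{abd}, $\p\log a=\p\log m+O(r^{-2})$, and therefore $\mathcal L\,d(a\xi)=\dv(m\xi)+O(r^{-2})$.

The form $\omega_0+\omega_1+\sum\omega_S+d(a\xi)$ is closed in $B'$ away from the marked points, and its periods lie in $\Lambda$. It is thus the differential of a map $f$ with values in $\mc/\Lambda$. We have shown that
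\begin{equation}\label{fbd}
|\p f-a|+|\pb f|\ls\rho^{-1},\qquad|D^2f|\ls\ep+\rho^{-2},\qquad|\det Df-m|\ls\rho^{-2}.
\end{equation}
There are at most two marked points in each square. So \eqref{rint} gives
\begin{equation}\label{rhoint}
\int_{B'}(1+\rho)^{-2}\log(2+\rho)\ls\int_Br^{-7/4}+\sum_S\log^2(2+\ell_S)\ls\sqrt n .
\end{equation}

\subsection{Estimating the energy}

\step{Step 4: The cells.} Let $\rho_0$ be a large constant. If $\rho(x)\ge\rho_0$, then by \eqref{fbd} the map $f$ lifts on $B(x,\rho(x)/2)$ to a diffeomorphism whose differential is close to a fixed similarity. Let $\mathsf H$ be the open Voronoi hexagon of $\Lambda$. We call {\it cells} the components of $f^{-1}(\mathsf H)$ which are contained in $\Sigma'\cap\{\rho\ge\rho_0\}$. For a cell $c$, the measure $\mu_c=\det Df\,\indic_c\,dx$ has mass one. Let $x_c$ be its barycenter, and let $\sigma_c=\delta_{x_c}-\mu_c$. The cells cover almost all of $\Sigma'\cap\{\rho\ge2\rho_0\}$. Hence
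\begin{equation}\label{left}
\Big|\mu-\sum_c\mu_c\Big|\ls(1+\rho)^{-2}\,\indic_{\Sigma'} .
\end{equation}

Let $I(c,c')=-\iint_{x\ne x'}\log|x-x'|\,d\sigma_c\,d\sigma_{c'}$. The measures $\sigma_c$ have zero mass and zero first moment, so $|I(c,c')|\ls(1+|x_c-x_{c'}|)^{-4}$. We claim that
\begin{equation}\label{cell}
\frac12\sum_{c'}I(c,c')\le w_\triangle-\frac14\log m(x_c)+C\kappa,\qquad\kappa:=\ep+\rho(x_c)^{-2}.
\end{equation}
We may assume that $\rho(x_c)\ge4\rho_0$. The cells at distance more than $\rho(x_c)/4$ contribute $O(\kappa)$. The others are the sets $f^{-1}(p+\mathsf H)$, $p\in\Lambda$, where $f$ is the lift sending $c$ to $\mathsf H$. Let $L=Df^{-1}(0)$. For $y\in\mathsf H$,
$$f^{-1}(p+y)-f^{-1}(p)=Ly+O\big(\kappa(1+|p|)\big),\qquad f^{-1}(p)-f^{-1}(0)=Lp+O(\kappa|p|^2).$$
We interpolate linearly between $f^{-1}$ and its affine approximation, keeping each point at the barycenter of its cell. The mass and the first moment remain zero. For large $p$, the two errors above are therefore multiplied by the fourth and the fifth derivatives of the logarithm respectively. For bounded $p$, we use that $\nab\log|x|$ is locally integrable. In both cases the interaction changes by $O(\kappa(1+|p|)^{-3})$, which is summable in $p$.

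Up to $O(\kappa)$, the left-hand side of \eqref{cell} is thus the same sum for the full affine honeycomb. Decomposing the logarithm into Gaussians, we find that this sum equals
$$w(L)=\int_0^\infty\Big(\sum_{p\ne0}G_t(Lp)-\frac1{t\det L}+e^{-\pi t}\Big)\frac{dt}{4t}.$$
The function $w$ is smooth, and $w(\lambda L)=w(L)+\frac12\log\lambda$. On $\{\det L=1\}$ the rotations are critical points of $w$, by the sixfold symmetry of $\Lambda$, and $w=w_\triangle$ there. Now \eqref{cell} follows from \eqref{fbd}. Summing it and using \eqref{rhoint} and \eqref{left}, we get
\begin{equation}\label{cells}
\frac12\sum_{c,c'}I(c,c')\le\cM+C\sqrt n .
\end{equation}

\step{Step 5: The remaining points.} From now on, $S$ ranges over the Whitney squares of $1+\rho$ which meet $\Sigma'$. By \eqref{rhoint}, $\sum_S\log(2+\ell_S)\ls\sqrt n$. By \eqref{fbd}, the negative part of $\mu-\sum\mu_c$ has mass at most $C$ in each $S$, with $C$ independent of $\rho_0$. If $\rho_0$ is large, a square which meets a cell lies in $\Sigma'$ and contains many components of $f^{-1}(\mathsf H)$. We may therefore discard boundedly many cells in each square, in such a way that $\mu_*=\mu-\sum_{\rm kept}\mu_c$ satisfies $0\le\mu_*(S)\ls1$ for all $S$. Discarding a cell changes the sum in \eqref{cells} by $O(1)$. So \eqref{cells} remains true for the kept cells.

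We round the masses $\mu_*(S)$ along spanning trees as in Step 2, now always downwards. This gives bounded integers $N_S\ge0$ and remainders in $[0,1)$. The adjacency graph has boundedly many components. The remainders at their roots add up to an integer, which we add to $N_S$ at one root. Then $\sum N_S=\mu_*(\mr^2)$. Our configuration consists of the points $x_c$ of the kept cells, and of $N_S$ independent uniform points in each $S$. It has exactly $n$ points.

Let $\sigma_*=\sum N_S|S|^{-1}\indic_S-\mu_*$. Its density is bounded by a constant times $(1+\rho)^{-2}+\indic_{\text{discarded cells}}$. So $\|\sigma_*\|_1+\|\sigma_*\|_2^2\ls\sqrt n$. We bound its Coulomb energy by exhibiting a field with divergence $\sigma_*$. Spreading $\mu_*$ uniformly inside $S$ requires a field supported in $S$ of energy $O(\log(2+\ell_S))$. Passing a remainder to an adjacent square costs $O(1)$. These fields have bounded overlap. The transfers between roots cost $O(\log n)$. Hence the Coulomb energy of $\sigma_*$ is $O(\sqrt n)$.

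Let $h_c=-\log*\sigma_c$. The expectation of $F$ is
$$\frac12\sum_{\rm kept}I(c,c')+\sum_{\rm kept}\int h_c\,d\sigma_*-\frac12\iint\log|x-x'|\,d\sigma_*d\sigma_*+\sum_S\frac{N_S}{2|S|^2}\iint_{S\times S}\log|x-x'| .$$
The last two terms are $O(\sqrt n)$. For the second one, let $k(z)$ be $z^{-2}$ with a smooth radial cutoff near $0$. The multipole expansion reads
$$h_c(z)=\re\big(q_c\,k(z-x_c)\big)+O\Big((1+|z-x_c|)^{-3}+\log^+\frac1{|z-x_c|}\Big),\qquad q_c=\frac12\int(z-x_c)^2d\sigma_c .$$
The error terms contribute $O(\sqrt n)$, by the bound on the density of $\sigma_*$. The coefficient $q_c$ vanishes for a regular hexagon. So $|q_c|\ls\ep+\rho(x_c)^{-1}$ and $\sum|q_c|^2\ls\sqrt n$. Convolution with $k$ is a truncated Beurling transform, and it maps $L^2$ to $H^2$. Hence $\sum_c|k*\sigma_*(x_c)|^2\ls\|\sigma_*\|_2^2\ls\sqrt n$. By the Cauchy--Schwarz inequality the second term is $O(\sqrt n)$.

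Some realization therefore has $F\le\cM+C\sqrt n$. Only $O(\sqrt n)$ of its points can lie outside $\Sigma'$, each at a bounded distance from it. So $n\sum\zeta(X_i)\ls\sqrt n$, and Proposition \ref{proup} is proved. \qed

\section{An equation for the orientation}\label{seceq}

We now consider a configuration with $\cE\le K\sqrt n$. The measure
$$\lambda=\sum_{x_i\text{ defect}}\delta_{x_i}+|e|^2dx$$
has mass at most $M:=C_K\sqrt n$. In this section and the next, $s\ge s_0$ is a length which stays fixed as $n\to\infty$, where $s_0$ is a large constant. We write $u_s=u*\varphi_s$. Implicit constants depend neither on $s$ nor on the integer $k$ below.

\begin{lem}\label{lemdev}
Assume that $B(x,2s)$ contains no defect. Then either $B(x,s)$ meets no regular triangle, or it is covered by regular triangles. In the second case there is a Lipschitz map $f:B(x,s)\to\mc$ which on each triangle is one of the affine maps used in \eqref{defpsi}.
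\end{lem}

\begin{proof}
Suppose that a point and its six neighbors are regular. In units of $m^{-1/2}$, the neighbors are at distance $d+O(\delta)$ from the point, and at least $d-2\delta$ from each other. The six angles between them are therefore $\frac\pi3+O(\delta)$. So consecutive neighbors are neighbors of each other, and the point is surrounded by six regular triangles. It follows that the union of the closed regular triangles is both open and closed in $B(x,s)$.

In the second case, each star of six triangles has a piecewise affine chart onto a star of $\Lambda$. This chart is unique up to an orientation preserving symmetry of $\Lambda$. Since the disc is simply connected, the charts can be continued to a single map.
\end{proof}

Across a side shared by two regular triangles, the jump of $\psi$ is controlled by their strains. Any other side of a regular triangle lies at a bounded distance from a defect. Since $\psi$ is supported in a set of area $O(n)$, we get $|D\psi|(\mr^2)\ls\int|e|+M\ls\sqrt{nM}+M$. Consequently
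\begin{equation}\label{close}
\|\psi-\psi_s\|_{L^1}=o(n).
\end{equation}
This bound on $D\psi$ is too weak for compactness, which would require $O(\sqrt n)$. The next lemma shows that the part of $\nab\psi$ which is linear in the strain is essentially a divergence.

Let $\mathsf De$ be the vector of $\mr^2$ whose complex form is $2i(\p e_2-\pb e_1)$. Thus $\mathsf De=\p_1(L_1e)+\p_2(L_2e)$, for two constant real linear maps $L_1$ and $L_2$. Let
$$\kappa(x)=s^{-2}\int_{B(x,s)}|e|^2+s^2\ep^2 .$$

\begin{lem}\label{lemeq}
If $B(x,2s)$ contains no defect, then at the point $x$
\begin{equation}\label{eqpsi}
\nab\psi_s=6i\,\psi_s\,(A+\mathsf De_s)+O(\kappa/s).
\end{equation}
\end{lem}

\begin{proof}
In the first case of Lemma \ref{lemdev} there is nothing to prove. In the second case, let $a=\p f$ and $b=\pb f$. The distance from $Df$ to $\sqrt{m(x)}\,SO(2)$ is $O(|e|+s\ep)$. We use the rigidity theorem of Friesecke, James and M\"uller \cite{fjm}: on a disc, the $L^2$ distance from a gradient to some fixed rotation is bounded by a constant times the $L^2$ norm of its distance to $SO(2)$. It gives a constant $a_0$ with $|a_0|^2=m(x)$ such that $a=a_0(1+v)$, where $v$ is bounded and the mean of $|v|^2$ on $B(x,s)$ is $O(\kappa(x))$.

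Let $\vartheta=-\im v$ and $\psi_0=(\bar a_0/|a_0|)^6$. Expanding \eqref{defpsi} at a point $y\in B(x,s)$, we find
$$\re v=e_1+\tfrac12\nab\log m(x)\cdot(y-x)+R_1,\qquad b/a_0=e_2+R_2,\qquad\psi=\psi_0(1+6i\vartheta)+R_3,$$
with $|R_j|\ls|v|^2+|e|^2+s^2\ep^2$. Each $R_j$ thus satisfies $|\nab(R_j)_s(x)|\ls\kappa/s$.

Since $f$ is single valued, $\pb a=\p b$ in the sense of distributions. We divide by $a_0$, mollify, and evaluate at $x$. This gives
$$2\pb\vartheta_s=2i\big(\p(e_2)_s-\pb(e_1)_s\big)-i\,\pb\log m+O(\kappa/s),$$
that is, $\nab\vartheta_s=\mathsf De_s+A+O(\kappa/s)$. Also $\nab\psi_s=6i\psi_0\nab\vartheta_s+O(\kappa/s)$. Finally, we may replace $\psi_0$ by $\psi_s(x)$, because $|\psi_s(x)-\psi_0|\ls\sqrt\kappa$ and $|\nab\vartheta_s(x)|\ls\sqrt\kappa/s$.
\end{proof}

\begin{pro}\label{propow}
Let $k\ge1$ be an integer. Let $\eta:\mr^2\to[0,1]$ be a Lipschitz function which vanishes within distance $2s$ of the defects. Then $u=\eta\,\psi_s^k$ satisfies
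\begin{equation}\label{equ}
\nab u=6ik\,uA+6ik\sum_{l=1,2}\p_l(u\,L_le_s)+\mathcal R,
\end{equation}
where $\mathcal R$ is supported in a disc of radius $O(\sqrt n)$ and
\begin{equation}\label{R}
|\mathcal R|\ls|\nab\eta|+k\frac\kappa s+k|e_s||\nab\eta|+k^2\eta\,|e_s|\Big(\ep+|\nab e_s|+\frac\kappa s\Big).
\end{equation}
\end{pro}

\begin{proof}
Since $|\psi_s|\le1$, Lemma \ref{lemeq} gives
$$\nab u=6ik\,u\,(A+\mathsf De_s)+\psi_s^k\nab\eta+O(k\eta\kappa/s).$$
In particular $|\nab u|\ls|\nab\eta|+k\eta(\ep+|\nab e_s|+\kappa/s)$. It remains to write $u\,\mathsf De_s=\sum_l\p_l(uL_le_s)-\sum_l\p_lu\,L_le_s$.
\end{proof}

At the original scale, the function $\tilde u(X)=u(X/\ep)$ thus satisfies
\begin{equation}\label{macro}
\nab\tilde u=6ik\,\tilde uA_0+\dv Z+\tilde{\mathcal R},\qquad\|Z\|_{L^2}\ls k\ep\sqrt M\to0,\qquad\|\tilde{\mathcal R}\|_{L^1}=\ep\|\mathcal R\|_{L^1}.
\end{equation}
All the terms are supported in a fixed disc. Over the support of $\mathcal R$ we have $\int\kappa\ls M$ and $\ep\int|e_s|\ls\sqrt M$.

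\section{Passage to the limit: proofs of Theorems \ref{thM} and \ref{thT}}\label{secend}

\subsection{Proof of Theorem \ref{thM}, part A}

Take $k=1$. Let $\eta$ rise linearly from $0$ to $1$ as the distance to the defects goes from $2s$ to $3s$. If $N$ is the number of defects, then $\int|\nab\eta|\ls sN$ and $\int|\nab\eta|^2\ls N$. Also $|e|\ls1$ and $\|\nab e_s\|_2\ls\|e\|_2/s$. So \eqref{R} gives
\begin{equation}\label{kone}
\|\mathcal R\|_{L^1}\ls sN+\sqrt{NM}+\frac Ms+\sqrt M .
\end{equation}
Choose $s=s_0$. By \eqref{macro}, $\nab\tilde u=Z'+\dv Z$, where $Z'$ is bounded in $L^1$ and $Z\to0$ in $L^2$. Hence
$$\tilde u=\Delta^{-1}\dv Z'+\Delta^{-1}\dv\dv Z .$$
The first term is the convolution of $Z'$ with a locally integrable kernel, so it is precompact in $L^1_{\rm loc}$. The second tends to $0$ in $L^2$. Since $|\{\eta\ne1\}|\ls s^2M$, \eqref{close} shows that $\tilde u-\Psi_n\to0$ in $L^1$. A subsequence of $\Psi_n$ therefore converges in $L^1$ to some $\Psi$, and $|D\Psi|(\mr^2)\le\limsup\|Z'\|_{L^1}\le C_K$.

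By \eqref{bound}, all the $X_i$ lie within $o(1)$ of $\Sigma$, so $|\Psi|\le\indic_\Sigma$. All but $O(M)$ of the points are surrounded by six regular triangles. The integral of $m$ over a regular triangle is $\frac12+O(|e|)$. Thus $\int m|\psi|=n-o(n)$, which gives $\int m_0|\Psi|=1$. Therefore $|\Psi|=\indic_\Sigma$.

\subsection{Proof of Theorem \ref{thM}, part B}

The diffuse part of $D(\Psi^k)$ grows linearly with $k$. We show that, once the conformal term is subtracted, the whole derivative is $o(k)$ along a sequence of integers $k$. Detecting $SBV$ functions through compositions is an idea found in \cite{am}. The gain comes from the first term of \eqref{R}: a defect contributes $O(s)$ to it, whatever the value of $k$.

Let $r(x)=\sup\{t\ge0:\lambda(B(x,t))<1\}$, which is a $1$-Lipschitz function. Let $\eta$ rise linearly from $0$ to $1$ as $r$ goes from $2s$ to $3s$. Where $\eta>0$ we have $\lambda(B(x,2s))<1$. So this disc contains no defect, and $|e_s(x)|\ls1/s$. Where $r\le3s$ we have $\lambda(B(x,4s))\ge1$. So the set $\{r\le3s\}$ has area $O(s^2M)$, and
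$$\int|\nab\eta|\ls sM,\qquad\int|\nab\eta|^2\ls M .$$

We now select the scale $s$. Let
$$\gamma(s)=\int_{\{s\le r\le4s\}}|e|^2+s^2\int|\nab e_s|^2 .$$
The first term bounds the integral of $|e_s|^2$ over the support of $\nab\eta$. The sets $\{2^j\le r\le2^{j+2}\}$ have bounded overlap, and $\sum_j|2^j\xi|^2|\hat\varphi(2^j\xi)|^2$ is bounded. By Plancherel's theorem, $\sum_j\gamma(2^j)\ls M$. Given a large integer $J$, there is thus $j\in[J,2J]$ such that $s=2^j$ satisfies $\gamma(s)\ls M/J$. After a further extraction, $j$ does not depend on $n$.

With this choice, \eqref{R} and the Cauchy--Schwarz inequality give
$$\frac{\|\mathcal R\|_{L^1}}{kM}\ls\frac sk+\frac1s+\frac1{\sqrt J}+\frac k{\sqrt M}+\frac k{s\sqrt J}+\frac k{s^2}.$$
We take $k=\lceil sJ^{1/4}\rceil$. As $n\to\infty$, the right-hand side is then $O(J^{-1/4})+o(1)$. Moreover $\tilde u\to\Psi^k$ in $L^1$. Passing to the limit in \eqref{macro}, we obtain
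\begin{equation}\label{ok}
\big|D(\Psi^k)-6ik\,\Psi^kA_0\,dX\big|(\mr^2)\le C_K\,k\,J^{-1/4}.
\end{equation}

Let $D^{\rm d}$ denote the sum of the absolutely continuous part and the Cantor part of the derivative. The chain rule \cite[Theorem 3.96]{afp} gives $D^{\rm d}(\Psi^k)=k\Psi^{k-1}D^{\rm d}\Psi$, where $\Psi$ stands for its approximate limit. This limit has modulus one in the interior of $\Sigma$. The jump part is singular with respect to the other parts. Hence \eqref{ok} implies
$$\big|D^{\rm d}\Psi-6i\,\Psi A_0\,dX\big|(\operatorname{int}\Sigma)\le C_K\,J^{-1/4}.$$
Since $J$ is arbitrary, the left-hand side is zero. So the Cantor part vanishes and \eqref{law2} holds.

\subsection{Proof of Theorem \ref{thM}, completed}

\step{Part C.} Let $U'$ be a disc, compactly contained in $U$, on which $\Delta\log m_0$ does not vanish. Assume that $\mathcal H^1(J_\Psi\cap U')<\infty$. Then $U'$ contains squares of arbitrarily small side $\ell$ in which $J_\Psi$ has length less than $\ell/2$. In such a square, the horizontal lines which avoid $J_\Psi$ form a set of positive measure, and so do the vertical ones.

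By Part B and the slicing theorem \cite[Section 3.11]{afp}, on almost every one of these lines $\Psi$ agrees with an absolutely continuous function, whose derivative is the tangential component of $6i\Psi A_0$. By Fubini's theorem we can choose two lines in each direction so that these functions agree at the four crossings. Let $\mathsf R$ be the rectangle they bound. Going around it, we find
$$1=\exp\Big(6i\oint_{\p\mathsf R}A_0\Big)=\exp\Big(-3i\int_{\mathsf R}\Delta\log m_0\Big).$$
This is impossible for small $\ell$, since the last integral is small and not zero. Hence $\mathcal H^1(J_\Psi\cap U')=\infty$.

Suppose next that, along some subsequence, $U$ contains only $o(\sqrt n)$ defects. We extract from it a limit $\Psi$ as in Part A. The estimate \eqref{R} is pointwise. So \eqref{kone} holds on $U'/\ep$, with $N$ the number of defects in $U$. In the limit we get $|D\Psi-6i\Psi A_0\,dX|(U')\le C_K/s$ for every $s\ge s_0$. Then $\mathcal H^1(J_\Psi\cap U')=0$, which contradicts what we have just proved.

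\step{Part D.} Fix $R\ge s_0$. Outside a set of area $o(n)$, the points $x\in\Sigma'$ satisfy $|\psi(x)|=1$ and $\lambda(B(x,2R))\le n^{-1/4}$. At such a point, $B(x,R)$ is covered by regular triangles whose strain is $o(1)$. So the configuration in this disc is within $o(1)$ of a triangular lattice of density $m(x)$ and orientation $\psi(x)$.

By \cite[Theorem 2]{ss}, the laws considered in Part D are tight, and their limit points are invariant under translations of the configuration. Since $\Psi_n\to\Psi$ in $L^1$, under any limit point the configuration is almost surely a translate of $m_0(X)^{-1/2}e^{i\theta(X)}\Lambda$. By invariance, the translation is uniformly distributed conditionally on $X$. \qed

\subsection{Proof of Theorem \ref{thT}}

In blown-up coordinates, $\mathbb P_n^\beta$ has a density proportional to $e^{-\beta\cE}$. Move each point of a Fekete set independently and uniformly in a disc of radius $n^{-1/4}$ around its position. The mean of the logarithmic interaction does not increase, by superharmonicity. The mean of the term containing $V$ increases by $O(\sqrt n)$. Theorem \ref{thE} and Jensen's inequality then give
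$$\int e^{-\beta\cE}\ge(\pi n^{-1/2})^n\,e^{-C\beta\sqrt n}.$$
On the other hand $\cE\ge-Cn+n\sum\zeta(X_i)$, so that $\int e^{-\cE}\le(Cn)^n$. Therefore
$$\mathbb P_n^\beta(\cE>K\sqrt n)\le\exp\big(Cn\log n+C\beta\sqrt n-(\beta-1)K\sqrt n\big).$$
For $\beta\ge\sqrt n\log n$ and $K$ large, this is at most $e^{-n}$. The last assertion follows from the Borel--Cantelli lemma. \qed

\end{document}
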